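\documentclass{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\arabic*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hs}{h_{\operatorname{slow}}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\restatedname}{}
\newtheorem*{restatedinner}{\restatedname}
\newenvironment{restated}[1]
  {\renewcommand{\restatedname}{Theorem \ref{#1}}\begin{restatedinner}}
  {\end{restatedinner}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
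\numberwithin{equation}{section}

\title{Slow entropy and smooth realization of $\Z^k$-actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katok and Thouvenot introduced slow entropy as an obstruction to the smooth realization of $\Z^k$-actions: in a smooth action, the information carried by a cube of side $n$ grows at most linearly in $n$.
We prove a converse.
If a free measure-preserving action of $\Z^k$ is generated by partitions whose entropy on such cubes is $O(n^\alpha)$ for some $\alpha<1$, then it is isomorphic to a $C^\infty$ action with an invariant Borel measure on any compact manifold of dimension at least $2k+2$.
For $k\ge2$ this is false at $\alpha=1$.
We also give a sufficient condition for being a factor of a smooth action in terms of Hamming covering numbers with slowly shrinking radius.
The radius has to shrink: there are actions of arbitrarily small slow entropy that are not factors of any Lipschitz action.
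\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The smooth realization problem asks which abstract measure-preserving systems arise from diffeomorphisms of compact manifolds.
In one form of the problem, the invariant measure has to be a smooth volume \cite[Problem 7.7]{FK04}; a zero entropy transformation with no such model was constructed recently in \cite{OAI26}.
In the other form, which is our subject, every invariant Borel probability measure is allowed.
For ergodic actions of $\Z$, this second form has a complete answer.
Finite entropy is necessary, by Kushnirenko's inequality \cite{Kus65}, and Lind and Thouvenot showed that it is sufficient \cite{LT77}.

For $k\ge2$, every smooth action of $\Z^k$ has entropy zero, so a finer invariant is needed.
Katok and Thouvenot introduced slow entropy for this purpose \cite{KT97}, and Ferenczi defined it independently for $\Z$ \cite{Fer97}.
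The theorem of Katok and Thouvenot says that for a smooth action, or even a Lipschitz one, the names on a cube of side $n$ can be mostly covered by $e^{O(n)}$ small Hamming balls.
They used it to find $\Z^2$-actions with zero entropy in all directions and no smooth model.
Since then Hochman has given a version for infinite measures \cite{Hoc12}, Lott has developed a relative theory \cite{Lot22}, and slow entropy has been computed for many systems; see the survey \cite{KKW24}.

These works provide obstructions and invariants.
They leave open whether the obstruction of Katok and Thouvenot is close to the truth, and we know of no general sufficient condition for smooth realization when $k\ge2$.
The argument of Lind and Thouvenot embeds the given system in a hyperbolic toral automorphism.
In higher rank such algebraic actions carry few invariant measures \cite{KS96}.
It is also hard to build an action by hand, because perturbing one generator usually destroys commutativity.

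In this paper we show that linear growth is the true threshold.
Every free action whose entropy grows like a smaller power of $n$ has a $C^\infty$ model.

\subsection{Definitions and notation}

We fix $k\ge1$, write $|\cdot|$ for the supremum norm, and put $F_r=\{v\in\Z^k:|v|\le r\}$ for real $r\ge0$.
A \textbf{system} $\X=(X,\mu,T)$ is a measure-preserving action of $\Z^k$ on a standard probability space.
It is \textbf{free} if $T^vx\ne x$ for all $v\neq0$ and a.e.\ $x$.
All partitions are finite.
For a partition $P$ and a finite set $F\subseteq\Z^k$, the name of $x$ is $P^F(x)=(P(T^vx))_{v\in F}$, and $H(P^F)$ is its Shannon entropy.

\begin{definition}
A \textbf{$C^r$ model} of $\X$ is an isomorphic system in which $\Z^k$ acts by $C^r$ diffeomorphisms of a compact manifold and the measure is an invariant Borel probability measure.
A \textbf{Lipschitz system} is one in which $\Z^k$ acts by bi-Lipschitz homeomorphisms of a compact metric space of finite upper box dimension, again with an invariant Borel probability measure.
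\end{definition}

\begin{definition}
Let $\PP_\alpha$ be the set of partitions $P$ such that $H(P^{F_n})=O(n^\alpha)$.
We say that $\X$ has \textbf{order at most $\alpha$} if $\PP_\alpha$ generates the $\sigma$-algebra of $X$ modulo $\mu$.
\end{definition}

This is an isomorphism invariant, in the spirit of entropy dimension \cite{FP07}.
The set $\PP_\alpha$ is closed under joins, translates and coarsening, so a single generating partition in $\PP_\alpha$ is enough.
Every system has order at most $k$.

For slow entropy we follow the notation of \cite{Lot22}.
The number $\cov(\mu,P,F,\eps)$ is the least number of sets that together have measure at least $1-\eps$, and on each of which the names $P^F(x)$ have normalized Hamming diameter at most $\eps$.
A \textbf{rate function} is an increasing unbounded function $U:\N\to(0,\infty)$, and
\[
\hs^U(\X)\ =\ \sup_P\ \sup_{\eps>0}\ \limsup_{n\to\infty}\frac{\cov(\mu,P,F_n,\eps)}{U(|F_n|)}.
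\]

\subsection{Outline of results}

Our main result is the following.

\begin{restated}{thm:main}
Let $\X$ be a free system of order at most $\alpha$ for some $\alpha<1$.
Then $\X$ has a $C^\infty$ model on every compact manifold of dimension at least $2k+2$.
The action in this model extends to a $C^\infty$ action of $\R^k$, and its generators can be taken arbitrarily $C^\infty$-close to the identity.
\end{restated}

For example, this applies to every free action with discrete spectrum, and to every free invariant measure on a subshift with at most $\exp(O(n^\alpha))$ patterns on $F_n$.

The proof has two parts.
In Section \ref{sec:hier} we organize $\X$ into a hierarchy of cubes, each labelled by one of a small number of words.
The Rokhlin lemma is not enough for this, because the positions of the towers can carry much more information than the names do.
We replace it by a marker lemma with control on complexity.
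The markers play the same role as those of Krieger \cite{Kri82}, and we select them by min-wise hashing \cite{Bro97}.
In Section \ref{sec:smooth} we build commuting vector fields that follow a given hierarchy.
As in the method of Anosov and Katok \cite{AK70}, commutativity comes from successive conjugations.
Unlike in that method, the time scales here grow slowly.
The perturbations are small because each one is supported where all earlier conjugations are trivial.

Section \ref{sec:sharp} begins by showing that the exponent is sharp.
Part (1) of the next theorem is the bound of Katok and Thouvenot, restated in our terms, and part (2) follows from a theorem of Hu \cite{Hu93}.

\begin{restated}{thm:sharp}
Let $k\ge2$.
\begin{enumerate}
\item Every Lipschitz system has order at most $1$.
\item There is a free ergodic system of order at most $1$, with every $T^v$ of finite entropy, that has no $C^2$ model.
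\end{enumerate}
\end{restated}

We then return to Hamming covering numbers.
If the radius is allowed to shrink logarithmically, they also give a sufficient condition.

\begin{restated}{thm:hamming}
Suppose that $\X$ has a generating partition $P$ such that
\[
\cov(\mu,P,F_n,1/\log n)\ \le\ \exp(n^\alpha)
\]
for some $\alpha<1$ and all large $n$.
Then $\X$ is a factor of a system that has a $C^\infty$ model.
\end{restated}

With a fixed radius, no unbounded rate function is enough.
In particular, slow entropy is not the only obstruction to Lipschitz realization.

\begin{restated}{thm:example}
Let $k\ge2$ and let $U$ be any rate function.
There is a free ergodic system $\X$, which is a two-point extension of an odometer, such that $\hs^U(\X)=0$ and $\X$ is not a factor of any Lipschitz system.
\end{restated}

We do not determine which systems of order exactly $1$ have smooth models.
We also make no claim about volume: the invariant measures that we construct need not be absolutely continuous.

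\section{Hierarchies}\label{sec:hier}

\subsection{Definitions}

For the rest of the paper, put
\[
N_n\ =\ 3^{n^2},\qquad K_n\ =\ N_{n+1}/N_n\ =\ 3^{2n+1},\qquad \eps_n\ =\ n^{-2}.
\]
We will use that $\sum\eps_n<\infty$, that $\eps_nK_{n-1}\to\infty$, and that $K_n$ and $(C/\eps_n)^{Cn}$ are $N_n^{o(1)}$ for every constant $C$.

\begin{definition}\label{def:hier}
A \textbf{hierarchy} for $\X$ consists of the following data, given for all large $n$:
\begin{itemize}
\item finite sets $\W_n$ of \textbf{words}, with $\log|\W_n|\le N_n^\alpha$ for some fixed $\alpha<1$;
\item maps $f_n:\W_{n+1}\times\Z^k\to\W_n\times F_{\eps_nN_n}$;
\item measurable maps $\omega_n:X\to\W_n$ and $v_n:X\to\Z^k$.
\end{itemize}
We require that there is an invariant set $X_0$ of full measure such that, for each $x\in X_0$ and $v\in\Z^k$, the following hold for all large $n$:
\begin{enumerate}[label=(H\arabic*)]
\item $|v_n(x)|\le(\frac12-7\eps_n)N_n$;
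\item $\omega_n(T^vx)=\omega_n(x)$ and $v_n(T^vx)=v_n(x)+v$;
\item there are $a,u\in\Z^k$ with $f_n(\omega_{n+1}(x),a)=(\omega_n(x),u)$ and $v_{n+1}(x)=N_na+u+v_n(x)$.
\end{enumerate}
We also require:
\begin{enumerate}[label=(H4)]
\item if $x\ne x'$ in $X_0$, then $(\omega_n(x),v_n(x))\ne(\omega_n(x'),v_n(x'))$ for infinitely many $n$.
\end{enumerate}
\end{definition}

One should think of $v_n(x)$ as the position of $x$ in a cube of side $N_n$ that is labelled by $\omega_n(x)$.
A cube of level $n+1$ is divided into slots of side $N_n$, indexed by $a$.
Its word determines, for each slot, the word and the small displacement $u$ of the cube of level $n$ in that slot.
The goal of this section is the following.

\begin{proposition}\label{prop:hier}
Every free system of order at most $\alpha$, where $\alpha<1$, has a hierarchy.
\end{proposition}

\subsection{Markers of low complexity}

In this subsection $C$ denotes constants that depend only on $k$.

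\begin{definition}
Let $N\ge9$.
An \textbf{$N$-grid} is a set of the form $\{\lceil\Gamma i+b\rceil:i\in\Z^k\}$, where $b\in\R^k$, the ceiling is taken in each coordinate, and $\Gamma$ is a real matrix with $\|\Gamma-N\id\|\le N^{-2}$.
Its \textbf{trace} on $F_r$ is its intersection with $F_r$.
\end{definition}

Distinct points of an $N$-grid are at least $N-2$ apart, and every point of $\R^k$ is within $N/2+2$ of the grid.

\begin{lemma}\label{lem:grids}
Let $N\ge9$.
\begin{enumerate}
\item For $r\ge N$, the $N$-grids have at most $r^C$ different traces on $F_r$.
\item There is $\ell=\ell(N)$ such that every subgroup $\Lambda\le\Z^k$ with $\Lambda\cap F_\ell=\{0\}$ is contained in $\Gamma\Z^k$ for some $\Gamma$ with $\|\Gamma-N\id\|\le N^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that $|b|\le N$.
The trace is determined by the signs of the numbers $(\Gamma i+b)_l-m$, where $|i|\le Cr$, $1\le l\le k$, and $m$ is an integer with $|m|\le r+1$.
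These are $r^{O(1)}$ affine functions of $(\Gamma,b)\in\R^{k^2+k}$, so they have $r^{O(1)}$ sign patterns.

For (2), the Haar measure of the annihilator of $\Lambda$ in $\T^k=\R^k/\Z^k$ has Fourier transform $1_\Lambda$.
As $\ell\to\infty$ it converges to Lebesgue measure, uniformly in $\Lambda$, so the annihilator becomes dense.
For large $\ell$ we can therefore find $\xi_1,\dots,\xi_k\in\R^k$, as close as we like to $e_1/N,\dots,e_k/N$, with $\langle\xi_l,\Lambda\rangle\subseteq\Z$.
Let $\Gamma$ be the inverse of the matrix with rows $\xi_l$.
\end{proof}

For $B\subseteq X$ and $x\in X$, write $B(x)=\{v\in\Z^k:T^vx\in B\}$.

\begin{lemma}\label{lem:markers}
Let $\X$ be free and of order at most $\alpha$, and let $N\ge9$ and $\eps>0$.
There is $Q\in\PP_\alpha$ such that for every large integer $L$ there is a random set $B\subseteq X$ with the following properties.
Every realization of $B$ is a union of cells of $Q^{F_{(4k+1)L}}$.
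For every integer $r\ge1$, if $x$ has law $\mu$ and is independent of $B$, then
\begin{enumerate}
\item with probability at least $1-Cr/L$, the set $B(x)\cap F_r$ is empty or is the trace of an $N$-grid;
\item with probability at least $1-\eps-Cr/L$, it is the trace of an $N$-grid.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be as in Lemma \ref{lem:grids}.
By freeness, there is a partition $Q$ such that, outside a set of measure less than $\eps$, we have $Q(T^vx)\ne Q(x)$ for all $0<|v|\le\ell$.
Since $\PP_\alpha$ is dense among partitions, we can take $Q\in\PP_\alpha$.
Let $L\ge\ell$.

\textbf{Step 1: periods.}
By a pattern we mean a $Q$-name $\xi$ on $F_{4kL}$.
Call it \emph{good} if $\xi(v)\ne\xi(0)$ for all $0<|v|\le\ell$.
A \emph{period} of $\xi$ is a vector $p\in F_{2L}$ such that $\xi(v+p)=\xi(v)$ whenever both sides are defined.
Let $\Lambda(\xi)$ be the group generated by the periods.

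We claim that $\Lambda(\xi)\cap F_\ell=\{0\}$ if $\xi$ is good.
Suppose that $q\in F_\ell$ is a sum of periods.
These periods, together with $-q$, have norm at most $2L$ and sum to zero.
The Steinitz lemma \cite{GS80} says that vectors of norm at most $1$ with sum zero in a $k$-dimensional normed space can be ordered so that all partial sums have norm at most $k$.
Apply it, and then rotate the order cyclically to put $-q$ last.
This gives a path from $0$ to $q$ inside $F_{4kL}$ whose steps are periods.
Hence $\xi(q)=\xi(0)$, and so $q=0$.
For each good $\xi$, we can now fix a matrix $\Gamma(\xi)$ as in Lemma \ref{lem:grids}(2) with $\Lambda(\xi)\subseteq\Gamma(\xi)\Z^k$.

\textbf{Step 2: selection.}
Say that $\xi$ \emph{occurs at $u$} in $x$ if $Q^{F_{4kL}}(T^ux)=\xi$.
For a finite set $F\subseteq\Z^k$, let $I(x,F)$ be the set of pairs $(\xi,i)$ such that $1\le i\le\#\{u\in F:\xi\text{ occurs at }u\}$.
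This set has $|F|$ elements and increases with $F$.
Give all pairs $(\xi,i)$ independent uniform priorities in $[0,1]$.
This is the only randomness in $B$.
Let $\xi(x)$ be the pattern in the pair of least priority in $I(x,F_L)$.
Given $x$, it is distributed as the pattern at a uniform point of $F_L$, so it is good with probability at least $1-\eps$.

If $\xi(x)$ is not good, we declare that $x\notin B$.
Otherwise choose $u\in F_L$ at which $\xi(x)$ occurs, and declare that $x\in B$ exactly when
\[
0\ \in\ \{\lceil\Gamma(\xi(x))\,i+u\rceil:i\in\Z^k\}.
\]
Two choices of $u$ differ by a period of $\xi(x)$, so they give the same grid.
Membership in $B$ depends only on the $Q$-name of $x$ on $F_{(4k+1)L}$.

\textbf{Step 3: stability.}
We may assume that $r<L$.
For $v\in F_r$ we have
\[
I(x,F_{L-r})\ \subseteq\ I(T^vx,F_L)\ \subseteq\ I(x,F_{L+r}).
\]
With probability $|F_{L-r}|/|F_{L+r}|\ge1-Cr/L$, the pair of least priority in the largest of these sets lies in the smallest.
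In that case all the points $T^vx$ with $v\in F_r$ select the same pattern $\xi$, and it occurs in $x$ at some $u\in F_{L-r}$.
This occurrence can be used for all of them.
So $B(x)\cap F_r$ is empty if $\xi$ is not good, and otherwise it is the trace of $\{\lceil\Gamma(\xi)i+u\rceil:i\in\Z^k\}$.
\end{proof}

\subsection{Small order implies a hierarchy}

\begin{proof}[Proof of Proposition \ref{prop:hier}]
Choose $\eta>0$ and $\alpha_1$ with $(1+\eta)(\alpha+\eta)<\alpha_1<1$.

\textbf{Step 1: markers.}
For each $n\ge2$, apply Lemma \ref{lem:markers} with $N=N_n$ and $\eps=\eps_n$.
Call the partition $Q_n$ and the random set $B_n$, and take $L=L_n$ so large that
\[
L_n\ge n^2N_{n+1},\qquad L_n^{\eta/(1+\eta)}\ge n^2,\qquad H(Q_n^{F_r})\le r^{\alpha+\eta}\ \text{ for all } r\ge L_n.
\]
Call a pair $(i,n)$ with $2\le i\le n$ \emph{far} if $L_i>N_n^{1+\eta}$, and \emph{near} otherwise.
Consider the following conditions:
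\begin{enumerate}[label=(\alph*)]
\item $B_n(x)\cap F_{2N_{n+1}}$ is the trace of an $N_n$-grid;
\item for the far pair $(i,n)$, the set $B_i(x)\cap F_{2N_n}$ is empty or is the trace of an $N_i$-grid.
\end{enumerate}
Condition (a) fails with probability $O(n^{-2})$.
For fixed $i$, the probabilities that (b) fails are $O(N_n/L_i)$, and their sum over the far pairs is $O(L_i^{-\eta/(1+\eta)})=O(i^{-2})$.
By the Borel--Cantelli lemma and Fubini's theorem, we can fix realizations of all the $B_n$ so that a.e.\ $x$ violates only finitely many of these conditions.

\textbf{Step 2: records.}
Choose a refining sequence of partitions in $\PP_\alpha$ that starts with the trivial partition and separates the points of a set of full measure.
Repeating its terms, we get such a sequence $(P_n)$ with $H(P_n^{F_{2N_n}})\le N_n^{\alpha+\eta}$.
The \emph{$(n,r)$-record} of $x$ consists of $P_n^{F_r}(x)$ and the sets $B_i(x)\cap F_r$ for $2\le i\le n$.

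We count the typical $(n,2N_n)$-records.
If $(i,n)$ is near, then $B_i(x)\cap F_{2N_n}$ is determined by $Q_i^{F_r}(x)$, where $r=(4k+3)N_n^{1+\eta}\ge L_i$.
So the $P_n$-name and the entries of all near pairs have joint entropy at most $h_n=nr^{\alpha+\eta}$.
By Markov's inequality, outside a set of measure $n^{-2}$ their joint value has probability at least $\exp(-n^2h_n)$, and there are at most $\exp(n^2h_n)$ such values.
By (b) and Lemma \ref{lem:grids}(1), the entries of the far pairs contribute a further factor $N_n^{O(n)}$.
Thus there are lists $\mathcal L_n$, with $|\mathcal L_n|\,|F_{N_n}|\le\exp(N_n^{\alpha_1})$ for large $n$, such that the $(n,2N_n)$-record of a.e.\ $x$ is in $\mathcal L_n$ for all large $n$.

\textbf{Step 3: centers.}
Suppose that $b\in B_n(x)$ has no other point of $B_n(x)$ within distance $N_n-N_{n-1}$, and that there are points of $B_{n-1}(x)$ within distance $N_{n-1}$ of $b$.
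Call the lexicographically first of these points a \emph{center of level $n$}.
Distinct centers of level $n$ are more than $N_n-3N_{n-1}$ apart.
Whether $0$ is a center is determined by the $(n,N_n)$-record.

If (a) holds for $n-1$ and $n$, and $n$ is large, then there is a center in $F_{(1/2+\eps_n)N_n}$.
Since centers are separated, the set of $x$ for which $0$ is a center has measure $O(N_n^{-k})$.
So the set of $x$ that have a center $c$ with $(\frac12-8\eps_n)N_n<|c|\le(\frac12+\eps_n)N_n$ has measure $O(\eps_n)$.
It follows that for a.e.\ $x$ and all large $n$,
\begin{equation}\label{eq:center}
\text{there is a center $c_n$ of level $n$ with }|c_n|\le(\tfrac12-8\eps_n)N_n.
\end{equation}
No other center of level $n$ lies in $F_{(1/2-7\eps_n)N_n}$.

\textbf{Step 4: the hierarchy.}
Let $\W_n$ consist of the $(n,N_n)$-records in which $0$ is a center, and which are obtained from a member of $\mathcal L_n$ by moving the origin to a point of $F_{N_n}$.
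Then $\log|\W_n|\le N_n^{\alpha_1}$.
If $x$ has a center $c\in F_{(1/2-7\eps_n)N_n}$ and the $(n,N_n)$-record of $T^cx$ is in $\W_n$, let $\omega_n(x)$ be that record and let $v_n(x)=-c$.
Elsewhere define these maps arbitrarily.

A word $\omega'\in\W_{n+1}$ prescribes an $(n,N_n)$-record at each point of $F_{N_{n+1}-N_n}$.
If there is exactly one $u\in F_{\eps_nN_n}$ for which it prescribes a record $\omega\in\W_n$ at $N_na+u$, put $f_n(\omega',a)=(\omega,u)$.
Otherwise define $f_n(\omega',a)$ arbitrarily.

Properties (H1) and (H2) follow from \eqref{eq:center} and Step 2.
Property (H4) holds because $(\omega_n(x),v_n(x))$ determines $P_n(x)$ for large $n$.
For (H3), note that $c_{n+1}\in B_n(x)$, and that $c_n$ is within $N_{n-1}$ of some $b\in B_n(x)$.
By (a), both $c_{n+1}$ and $b$ lie in one $N_n$-grid.
They are $O(K_n)$ grid steps apart, and $K_nN_n^{-2}\to0$, so $|b-c_{n+1}-N_na|\le2$ for some $a\in\Z^k$.
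Therefore $c_n-c_{n+1}=N_na+u$ with $|u|\le N_{n-1}+2\le\eps_nN_n$.
No other center of level $n$ is this close to $c_{n+1}+N_na$, so $f_n(\omega_{n+1}(x),a)=(\omega_n(x),u)$.
Finally, we get $X_0$ by intersecting all translates of the set of full measure on which these statements hold.
\end{proof}

\section{Smooth models}\label{sec:smooth}

\begin{theorem}\label{thm:main}
Let $\X$ be a free system of order at most $\alpha$ for some $\alpha<1$.
Then $\X$ has a $C^\infty$ model on every compact manifold of dimension at least $2k+2$.
The action in this model extends to a $C^\infty$ action of $\R^k$, and its generators can be taken arbitrarily $C^\infty$-close to the identity.
\end{theorem}

We deduce this from Proposition \ref{prop:hier} and the following statement.

\begin{proposition}\label{prop:smooth}
Suppose that $\X$ has a hierarchy.
Then there are commuting $C^\infty$ vector fields $V_1,\dots,V_k$ on $\R^{2k+2}$, supported in $[-1,1]^{2k+2}$ and arbitrarily $C^\infty$-small, and an injective measurable map $\Phi:X_0\to\R^{2k+2}$, such that
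\[
\Phi(T^vx)\ =\ \exp\Big(\sum_lv_lV_l\Big)\Phi(x)\qquad\text{for all }x\in X_0\text{ and }v\in\Z^k.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An injective Borel map between standard Borel spaces is an isomorphism onto its image.
So the action of Proposition \ref{prop:smooth}, with the measure $\Phi_*\mu$, is isomorphic to $\X$.
In higher dimensions, multiply all the $V_l$ by a bump function of the additional coordinates that equals $1$ at $0$.
The fields still commute, because the additional coordinates are first integrals.
Now place them in a chart of the given manifold.
\end{proof}

Here is the idea of the construction.
The phase space is a product of two \emph{registers}.
At stage $n$, the first register holds a position in a cube of level $n$ and a code for the word of that cube.
We store the data of level $n+1$ in the second register.
Whenever an orbit enters a slot, we contract the first register by a factor $e^{-2d_n}$, move it by an amount of order $e^{-d_n}$ that depends on the second register, and expand it by $e^{d_n}$.
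This loads the word of the slot.
Reading the second register is exponentially expensive, but the factor $e^{-d_n}$ pays for it if $d_n\gg\log|\W_{n+1}|$.
The contraction and expansion are slow if $d_n\ll N_n$.
These two conditions are compatible precisely because $\alpha<1$.
Afterwards a small part of the first register is reused for level $n+2$.

\subsection{Registers}

Fix a hierarchy with exponent $\alpha$, fix $\alpha'\in(\alpha,1)$, and put $d_n=N_n^{\alpha'}$.
Then
\begin{equation}\label{eq:depth}
\log|\W_{n+1}|=o(d_n),\qquad \log N_{n+1}=o(d_n),\qquad d_{n-1}=o(d_n).
\end{equation}
Choose equally spaced \textbf{codes} $c(\omega)\in[1,2]$ for the words $\omega\in\W_n$, at least $1/|\W_n|$ apart.
We work with $n\ge n_0$, where $n_0$ is large.
We write $\|\cdot\|_r$ for the $C^r$ norm.
Terms $o(1)$ refer to $n\to\infty$ with $r$ fixed, and they do not depend on $n_0$.

The \textbf{register} is $Z=\T^k\times(-5,5)$, with coordinates $z=(\theta,w)$.
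We write $|\theta|$ for the distance from $\theta$ to $0$, and identify $\{|\theta|<\frac12\}$ with a cube in $\R^k$.
Fix smooth compactly supported functions $\varphi,\kappa:(-5,5)\to[0,1]$ such that $\varphi=1$ on $[0,3]$, the support of $\varphi$ lies in $(-1,4)$, and $\kappa=1$ on $[-\frac92,\frac92]$.
The commuting fields $D_l=\varphi(w)\,\partial/\partial\theta_l$ generate the action
\[
A^\tau(\theta,w)\ =\ (\theta+\varphi(w)\tau,\ w),\qquad\tau\in\R^k.
\]
Let $p=(0,-3)$, and define the \textbf{core} and the \textbf{parking box} by
\[
C_n\ =\ \{|\theta|\le\tfrac12-6\eps_n,\ 0\le w\le3\},\qquad \Pi_n\ =\ \{|z-p|<\eps_n\}.
\]
These sets are disjoint, and $A^\tau$ fixes every point of $\Pi_n$.

The torus $\T^k$ embeds in $\R^{k+1}$ as a hypersurface, so we can fix a smooth embedding $\iota$ of $\T^k\times[-5,5]$ in $(-1,1)^{k+1}$.
Put $\iota_n=p+\eps_n\iota$, an open embedding of $Z$ in $\Pi_n$.
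We write points of $Z\times Z$ as $(z,y)$, with $z=(\theta,w)$ and $y=(\theta',w')$.
The fields $D_l$ act on the first factor, and $D_l'$ denotes the same field on the second.
Define open embeddings $j_n:Z\times Z\to(-1,1)^{2k+2}$ by
\[
j_{n_0-1}(z,y)=(\iota(z),\iota(y)),\qquad j_{n+1}(y,z)=j_n(\iota_n(z),y).
\]
Pushing a compactly supported field forward by $(y,z)\mapsto(\iota_m(z),y)$ multiplies its $C^r$ norm by at most $C_r\eps_m^{-r}$.
Doing this at most $n$ times gives
\begin{equation}\label{eq:charts}
\|(j_n)_*Y\|_r\ \le\ N_n^{o(1)}\|Y\|_r
\end{equation}
for every compactly supported field $Y$ on $Z\times Z$.

\subsection{The conjugation at one level}

Consider the following commuting fields on $Z\times Z$:
\[
E_l\ =\ N_n^{-1}D_l+N_{n+1}^{-1}\kappa(w)D_l'.
\]
Call $a\in\Z^k$ a \textbf{slot} if the cube $\{|K_n\theta'-a|\le\frac12\}$ is contained in $\{|\theta'|\le\frac12-6\eps_{n+1}\}$.

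\begin{lemma}\label{lem:conj}
For each $n\ge n_0$ there is a diffeomorphism $G_n$ of $Z\times Z$ with the following properties.
\begin{enumerate}
\item $G_n$ is the identity on $\Pi_n\times(Z\setminus C_{n+1})$.
\item $(G_n)_*E_l=N_n^{-1}D_l+Y_l$, where $Y_l$ has compact support, vanishes on $C_n\times Z$, and satisfies $\|Y_l\|_r\le N_n^{\alpha'-1+o(1)}$ for every $r$.
\item Let $a$ be a slot and let $f_n(\omega',a)=(\omega,u)$.
Let $z\in\Pi_n$ and $y=(\theta',w')$, with $|\theta'|<\frac12$ and $|w'-c(\omega')|\le e^{-d_n}$.
Define a point of $\R^k\times\R$ by
\[
\hat z\ =\ (\hat\theta,\hat w)\ =\ \big(K_n\theta'-a-u/N_n,\ c(\omega)\big)+e^{-d_n}(z-p).
\]
If $|\hat\theta|\le\frac12-6\eps_n$, then $G_n(z,y)=\big(\hat z,\ (\theta'-\hat\theta/K_n,\ w')\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $N,K,\eps,d$ for $N_n,K_n,\eps_n,d_n$.
All cutoff functions below are chosen with derivatives of order $r$ bounded by $C_r\eps^{-r}$.

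\textbf{Step 1: loading a word.}
Let $\Delta=\{|\theta|\le\eps,\ -3\le w\le2\}$, a convex set that contains $p$.
For each slot $a$, choose a smooth map $t_a:(-5,5)\to\Delta$ such that
\[
t_a(w')=(-u/N,\ c(\omega))\qquad\text{whenever } f_n(\omega',a)=(\omega,u)\text{ and }|w'-c(\omega')|\le e^{-d}.
\]
Using disjoint bump functions around the codes, and \eqref{eq:depth}, we can do this with
\begin{equation}\label{eq:read}
\|t_a\|_r\ \le\ C_r|\W_{n+1}|^r\ =\ e^{o(d)}.
\end{equation}
Let $\chi$ be a cutoff that equals $1$ on $\{|\theta|\le2\eps,\ -4\le w\le3\}$ and is supported in $\{|\theta|<3\eps,\ |w|<\frac92\}$.
Fix smooth functions $\rho:[0,1]\to[0,2]$ and $\pi:[0,1]\to[0,1]$ such that
\begin{gather*}
\rho(0)=0,\qquad \rho=2\text{ on }[\tfrac13,\tfrac23],\qquad \rho\ge1\text{ on }[\tfrac23,1],\qquad \rho(1)=1,\\
\pi=0\text{ on }[0,\tfrac13],\qquad \pi=1\text{ on }[\tfrac23,1].
\end{gather*}
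For fixed $a$ and $w'$, put $t=t_a(w')$ and consider the time-dependent field on $Z$ given by
\[
J_s(z)\ =\ \chi(z)\Big(-d\,\rho'(s)\,(z-p)+e^{-d}\pi'(s)\,(t-p)\Big),\qquad 0\le s\le1.
\]
By \eqref{eq:read}, its $C^r$ norm as a function of $(s,z,w')$ is at most $dN^{o(1)}$.
Let $\gamma_s$ be its flow from time $0$ to time $s$.
For $z\in\Pi_n$ we have
\[
\gamma_s(z)\ =\ p+e^{d(1-\rho(s))}\pi(s)\,(t-p)+e^{-d\rho(s)}(z-p).
\]
Indeed, both coefficients lie in $[0,1]$, so this path stays within $\eps$ of $\Delta$, where $\chi=1$.
It solves the differential equation because $\rho=2$ wherever $\pi'\ne0$.
In particular,
\begin{equation}\label{eq:load}
\gamma_1(z)\ =\ t_a(w')+e^{-d}(z-p)\qquad\text{for } z\in\Pi_n.
\end{equation}

\textbf{Step 2: loading at the edge of each slot.}
Let $\sigma:\R^k\to[0,1]$ be a cutoff that equals $1$ for $|\tau|\le\frac12-2\eps$ and $0$ for $|\tau|\ge\frac12-\eps$.
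Let $\psi:(-5,5)\to[0,1]$ be a cutoff that equals $1$ on $[\frac12,\frac52]$ and is supported in $(0,3)$.
If $y=(\theta',w')$ and $|K\theta'-a|\le\frac12$ for a slot $a$, put
\[
\tau=K\theta'-a,\qquad s=\sigma(\tau)\psi(w'),\qquad g_y=A^\tau\circ\gamma_s\circ A^{-\tau},
\]
where $\gamma_s$ is the flow defined by $a$ and $w'$.
For all other $y$, put $g_y=\id$.
Since $s=0$ near the boundary of each slot, $G(z,y)=(g_y(z),y)$ is a diffeomorphism of $Z\times Z$.
It is the identity if $y\notin C_{n+1}$ or $|w|\ge\frac92$.

We compute $G_*E_l$ on the set where $|w|<\frac92$, $0<w'<3$ and $\theta'$ lies in a slot.
There $\kappa(w)=\varphi(w')=1$, so along $N_{n+1}^{-1}D_l'$ the variable $\tau$ moves with velocity $e_l/N$ and $w'$ is constant.
Differentiate the three factors of $g_y$ in this direction, and use that $A^\tau$ preserves $D_l$.
The result is
\[
\dot g_y\circ g_y^{-1}\ =\ N^{-1}D_l+R_l-(g_y)_*(N^{-1}D_l),\qquad R_l\ =\ N^{-1}\psi(w')\,\partial_l\sigma(\tau)\,(A^\tau)_*J_s.
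\]
The first component of $G_*E_l$ is $(g_y)_*(N^{-1}D_l)+\dot g_y\circ g_y^{-1}$.
Hence, with $R_l=0$ elsewhere,
\[
G_*E_l\ =\ E_l+R_l.
\]
The field $R_l$ has compact support, and it involves only the generator $J_s$ and not the flow $\gamma_s$.
Each differentiation of $\tau$ or $s$ costs a factor $O(K/\eps)=N^{o(1)}$, so
\[
\|R_l\|_r\ \le\ dN^{-1+o(1)}\ =\ N^{\alpha'-1+o(1)}.
\]
Moreover, $R_l$ vanishes on $C_n\times Z$.
To see this, suppose that $\partial_l\sigma(\tau)\ne0$, so that $\frac12-2\eps\le|\tau|\le\frac12$.
If $z\in C_n$, then $A^{-\tau}z=(\theta-\tau,w)$, and the distance from $\theta-\tau$ to $0$ in $\T^k$ is at least $4\eps$.
So $A^{-\tau}z$ is outside the support of $\chi$.

\textbf{Step 3: stopping the second register on the core.}
Let $\beta:Z\to\R^k$ be a smooth map that equals $\theta$ on $C_n$ and has compact support in $\{|\theta|<\frac12,\ -1<w<4\}$, with derivatives of order $r$ bounded by $C_r\eps^{-r}$.
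Define
\[
\Theta(z,y)\ =\ \big(z,\ A^{-\beta(z)/K}y\big),\qquad G_n\ =\ \Theta\circ G.
\]
Then $(G_n)_*E_l=N^{-1}D_l+Y_l$, where
\[
Y_l\ =\ N_{n+1}^{-1}\sum_{m=1}^k\big(\kappa(w)\delta_{lm}-D_l\beta_m(z)\big)D_m'\ +\ \Theta_*R_l.
\]
On $C_n$ we have $\kappa=1$ and $D_l\beta_m=\delta_{lm}$, so the sum vanishes on $C_n\times Z$.
So does $\Theta_*R_l$, because $\Theta$ preserves $z$.
Both terms have compact support.
The derivatives of $\Theta^{\pm1}$ of each order are $N^{o(1)}$, and this proves (2).
Property (1) holds because $\beta=0$ on $\Pi_n$.

In the situation of (3), we have $|K\theta'-a|\le\frac12-4\eps$ and $\psi(w')=1$, so $s=1$.
Also $A^{-\tau}z=z$.
By \eqref{eq:load}, the point $\gamma_1(z)$ has its last coordinate in $[0,3]$, so $A^\tau$ translates it by $(\tau,0)$.
Thus $g_y(z)=\hat z$.
Since $\hat z\in C_n$ and $\varphi(w')=1$, the formula for $\Theta$ gives (3).
\end{proof}

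\subsection{The limit action}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
\textbf{Step 1: the induction.}
We construct commuting fields $V^n_1,\dots,V^n_k$ on $\R^{2k+2}$ and open embeddings $\Psi_n:Z\times Z\to\R^{2k+2}$ such that
\begin{enumerate}[label=(S\arabic*)]
\item $V_l^n=(\Psi_n)_*(N_n^{-1}D_l)$ on the image of $\Psi_n$;
\item $\Psi_n=j_n$ outside $C_n\times Z$.
\end{enumerate}
To start, take $\Psi_{n_0}=j_{n_0}$ and $V^{n_0}_l=(j_{n_0-1})_*(N_{n_0}^{-1}\kappa(w)D_l')$, extended by zero.
Given stage $n$, take $G_n$ and $Y_l$ from Lemma \ref{lem:conj} and put
\[
V_l^{n+1}\ =\ V_l^n+(\Psi_n)_*Y_l,\qquad \Psi_{n+1}(y,z)\ =\ \Psi_n\big(G_n(\iota_n(z),y)\big).
\]
On the image of $\Psi_n$ we have $V_l^{n+1}=(\Psi_n\circ G_n)_*E_l$, and outside a compact subset of that image we have $V_l^{n+1}=V_l^n$.
So the new fields commute.
Property (S1) for $n+1$ holds because $E_l=N_{n+1}^{-1}D_l'$ on $\Pi_n\times Z$.
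Property (S2) for $n+1$ follows from Lemma \ref{lem:conj}(1), since $\Pi_n$ is disjoint from $C_n$.

\textbf{Step 2: convergence.}
The derivatives of $\Psi_n$ are exponentially large on $C_n\times Z$, but $Y_l$ vanishes there.
By (S2), therefore,
\begin{equation}\label{eq:increment}
V_l^{n+1}-V_l^n\ =\ (j_n)_*Y_l.
\end{equation}
By \eqref{eq:charts} and Lemma \ref{lem:conj}(2), this has $C^r$ norm at most $N_n^{\alpha'-1+o(1)}$, which is summable for every $r$.
So the $V^n_l$ converge in $C^\infty$ to commuting fields $V_l$ supported in $[-1,1]^{2k+2}$.
These are arbitrarily $C^\infty$-small if $n_0$ is large.

We claim that
\begin{equation}\label{eq:final}
V_l\ =\ V_l^n\qquad\text{on }\Psi_n(C_n\times Z).
\end{equation}
The increment \eqref{eq:increment} at stage $n$ vanishes on this set.
Every later increment is supported in $j_{n+1}(Z\times Z)\subseteq j_n(\Pi_n\times Z)=\Psi_n(\Pi_n\times Z)$, which is disjoint from it.

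\textbf{Step 3: the coding.}
For $x\in X_0$ and large $n$, put
\[
z_n(x)\ =\ \big(v_n(x)/N_n,\ c(\omega_n(x))\big),\qquad I_n(x)\ =\ \{z:|z-z_n(x)|\le e^{-d_{n-1}}\}.
\]
By (H1), $I_n(x)\subseteq C_n$.
Let $Z_0=\T^k\times[0,3]$, and define the compact set
\[
S_n(x)\ =\ \Psi_n\big(I_n(x)\times Z_0\big).
\]
Choose $m\ge n_0$ so that (H1) and (H3) hold for $x$ at all levels $n\ge m$.
For such $n$, take $a$ and $u$ from (H3).
Then $|N_na|+N_n/2\le|v_{n+1}(x)|+2N_n$, so $a$ is a slot by (H1).

Write $\Xi_n(y,z)=G_n(\iota_n(z),y)$, so that $\Psi_{n+1}=\Psi_n\circ\Xi_n$.
Let $(y,z)\in I_{n+1}(x)\times Z_0$.
By (H3), the point $\hat z$ that Lemma \ref{lem:conj}(3) associates to $(\iota_n(z),y)$ is
\[
\hat z\ =\ z_n(x)+\Big(K_n\big(\theta'-v_{n+1}(x)/N_{n+1}\big),\ 0\Big)+e^{-d_n}\eps_n\iota(z).
\]
Its distance from $z_n(x)$ is at most $(K_n+1)e^{-d_n}\le e^{-d_{n-1}}$, by \eqref{eq:depth}.
So $\hat z\in I_n(x)\subseteq C_n$, and the lemma gives
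\[
\Xi_n(y,z)\ =\ \big(\hat z,\ (\theta'-\hat\theta/K_n,\ w')\big).
\]
These formulas show that $\Xi_n$ maps $I_{n+1}(x)\times Z_0$ into $I_n(x)\times Z_0$, with Lipschitz constant at most $CK_n$ and with image of diameter at most $CK_ne^{-d_n}$.
Hence $S_{n+1}(x)\subseteq S_n(x)$.
Since $\Psi_m$ is Lipschitz on the compact set $I_m(x)\times Z_0$, we also get
\[
\operatorname{diam}S_{n+1}(x)\ \le\ C(x)\,e^{-d_n}\prod_{i=m}^nCK_i\ \le\ C(x)\,C^nN_{n+1}e^{-d_n}\ \longrightarrow\ 0.
\]
Let $\Phi(x)$ be the single point of $\bigcap_{n\ge m}S_n(x)$.
The map $\Phi$ is measurable, because it is the pointwise limit of $\Psi_n(z_n(x),y_0)$ for any fixed $y_0\in Z_0$.

\textbf{Step 4: equivariance and injectivity.}
Let $v\in\Z^k$.
For large $n$, (H2) shows that $I_n(T^vx)=A^{v/N_n}I_n(x)$.
Both sets lie in the convex set $C_n$.
By (S1) and \eqref{eq:final}, the map $\exp(\sum_lv_lV_l)$ sends $S_n(x)$ onto $S_n(T^vx)$.
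Letting $n\to\infty$ gives the required equivariance.

Finally, suppose that $\Phi(x)=\Phi(x')$.
Since $\Psi_n$ is injective, $I_n(x)$ meets $I_n(x')$ for all large $n$.
By \eqref{eq:depth}, the diameter of these boxes is smaller than both $1/N_n$ and $1/|\W_n|$.
So $v_n(x)=v_n(x')$ and $\omega_n(x)=\omega_n(x')$ for all large $n$, and (H4) gives $x=x'$.
\end{proof}

\section{Sharpness and the relationship to slow entropy}\label{sec:sharp}

\subsection{The exponent one}

\begin{theorem}\label{thm:sharp}
Let $k\ge2$.
\begin{enumerate}
\item Every Lipschitz system has order at most $1$.
\item There is a free ergodic system of order at most $1$, with every $T^v$ of finite entropy, that has no $C^2$ model.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) we follow the argument of \cite{KT97}.
Let $\lambda$ be a Lipschitz constant for the generators and their inverses.
Fix a point $x_0$.
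The measure of the ball of radius $r$ about $x_0$ is a monotone function of $r$, so for a.e.\ $r$ the set $\{x:|\operatorname{dist}(x,x_0)-r|\le t\}$ has measure $O(t)$.
Let $P$ be the partition into such a ball and its complement.

Divide the space into $e^{O(n)}$ pieces of diameter at most $\lambda^{-kn}e^{-n}$.
The piece that contains $x$ determines $P^{F_n}(x)$, unless some $T^vx$ with $v\in F_n$ lies in the shell of width $e^{-n}$ about the sphere.
This exception has probability $O(|F_n|e^{-n})$.
Hence $H(P^{F_n})=O(n)$.
Such balls generate the Borel $\sigma$-algebra, which proves (1).

For (2), enumerate the surjective homomorphisms $\ell_i:\Z^k\to\Z$.
Let $S_i$ be a Bernoulli shift of entropy $h_i>0$, where $\sum h_i\|\ell_i\|<\infty$.
Let $\X$ be the product of the actions $v\mapsto S_i^{\ell_i(v)}$.
It is free and weakly mixing.
The independent generator of each $S_i$ belongs to $\PP_1$, so $\X$ has order at most $1$.
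Also
\[
h(T^v)\ =\ \sum_ih_i|\ell_i(v)|\ <\ \infty.
\]
If $v$ and $v'$ are linearly independent, then some $\ell_i$ takes opposite signs on them, so $h(T^{v+v'})<h(T^v)+h(T^{v'})$.

On the other hand, an ergodic $C^2$ action of $\Z^k$ has finitely many nonzero Lyapunov functionals.
By Hu's theorem \cite{Hu93} (see also \cite{BRHW23}), $h(T^{v+v'})=h(T^v)+h(T^{v'})$ whenever $v$ and $v'$ lie in the same component of the complement of their kernels.
Each component is an open cone, so it contains two linearly independent integer vectors.
Therefore $\X$ has no $C^2$ model.
\end{proof}

\subsection{A sufficient condition in terms of covering numbers}

\begin{theorem}\label{thm:hamming}
Suppose that $\X$ has a generating partition $P$ such that
\[
\cov(\mu,P,F_n,1/\log n)\ \le\ \exp(n^\alpha)
\]
for some $\alpha<1$ and all large $n$.
Then $\X$ is a factor of a system that has a $C^\infty$ model.
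\end{theorem}

\begin{proof}
By Proposition \ref{prop:smooth}, it is enough to find an extension of $\X$ that has a hierarchy.
Use $P$ to regard $\mu$ as a measure on $\mathcal A^{\Z^k}$, where $\mathcal A$ is finite.
Let $\square_n=F_{(N_n-1)/2}$.
Since $K_n$ is odd, $\square_{n+1}$ is tiled by translates $N_na+\square_n$.
By hypothesis, for all large $n$ there are a set $\W_n\subseteq\mathcal A^{\square_n}$ with $\log|\W_n|\le N_n^\alpha$ and a map $q_n:\mathcal A^{\square_n}\to\W_n$ that changes the restriction of $x$ to $\square_n$ by an average Hamming distance $O(n^{-2})$.
We may assume that every word of $\W_n$ has positive probability of being the image.

We choose maps $f_{n,a}:\W_{n+1}\to\W_n$ at random.
Independently for each $n$ and each $\omega'\in\W_{n+1}$, sample a name on $\square_{n+1}$ according to $\mu$, conditioned on its image under $q_{n+1}$ being $\omega'$.
Let $f_{n,a}(\omega')$ be the image under $q_n$ of its restriction to $N_na+\square_n$.

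Let $o$ be a Haar distributed point of the odometer $\varprojlim\Z^k/N_n\Z^k$, independent of $x$.
It determines nested tilings of $\Z^k$ by translates of the $\square_n$.
Fix a large $J$.
Define $x^J\in\mathcal A^{\Z^k}$ by applying $q_J$ to $x$ on each tile of level $J$.
For $n<J$, define $x^n$ by applying the maps $f_{n,a}$ to $x^{n+1}$ on each tile of level $n+1$.
For $n>J$, put $x^n=x^J$.
Given the maps $f_{n,a}$, the law $\lambda_J$ of $(x,o,(x^n)_n)$ is an invariant measure on a compact space.
Let $e_n^J=\lambda_J\{x^n(0)\ne x^{n+1}(0)\}$.

Average over the random maps.
By downward induction on $n$, the word of $x^n$ on the tile that contains $0$ has the law of $q_n(x|_{\square_n})$, and it is independent of the position of $0$ in that tile.
Moreover, the words at levels $n+1$ and $n$ have the same joint law as the images under $q_{n+1}$ and $q_n$ of a single name.
So the expectation of $e_n^J$ is $O(n^{-2})$ for $n<J$.
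By Fatou's lemma, we can fix the maps so that $\sum_{n<J}n^{1/2}e_n^J$ is bounded along some sequence of $J$.
Let $\lambda$ be a weak limit point of the $\lambda_J$ along this sequence.
Then
\[
\lambda\{x^m(0)\ne x(0)\}\ =\ O(m^{-1/2}).
\]
Thus $x$ is a measurable function of $(o,(x^n)_n)$, and $\X$ is a factor of the system formed by these variables under $\lambda$.

This system has a hierarchy.
Let $v_n\in\square_n$ be the position of $0$ in its tile of level $n$, let $\omega_n$ be the word of $x^n$ on that tile, and put $f_n(\omega',a)=(f_{n,a}(\omega'),0)$ whenever $f_{n,a}$ is defined.
Properties (H1) and (H2) follow from the Borel--Cantelli lemma.
Property (H3) is a closed condition that holds under $\lambda_J$ for $J>n$, so it holds under $\lambda$.
For (H4), the tiles that contain $0$ exhaust $\Z^k$, and $\omega_n$ determines all the $x^m$ with $m\le n$ on its tile.
\end{proof}

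\subsection{Slow entropy alone is not sufficient}

The following example alternates independent and periodic behavior, as do the examples of \cite{KT97}.
Here the independent behavior is confined to a proportion $1/j$ of the space at the $j$th scale.
This is invisible at any fixed Hamming radius.
But $\sum1/j=\infty$, and so it cannot be avoided by changing the partition.

\begin{theorem}\label{thm:example}
Let $k\ge2$ and let $U$ be any rate function.
There is a free ergodic system $\X$, which is a two-point extension of an odometer, such that $\hs^U(\X)=0$ and $\X$ is not a factor of any Lipschitz system.
\end{theorem}

\begin{proof}
\textbf{Step 1: construction.}
Put $p_1=1$.
For $j\ge2$, let $m_j$ be a multiple of $2^jkp_{j-1}$ such that $U(m_j)\ge jp_{j-1}^k$, and put
\[
n_j=m_j^j,\qquad b_j=(n_j/m_j)^k,\qquad p_j=j2^{b_j}n_j.
\]
Cut $[0,p_j)^k$ into \emph{boxes} of side $n_j$, and cut each box into $b_j$ \emph{blocks} of side $m_j$.
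Declare a proportion $1/j$ of the boxes to be \emph{active}.
Choose $s_j:\Z^k/p_j\Z^k\to\Z/2\Z$ so that it is constant on blocks, vanishes on inactive boxes, and takes each of the $2^{b_j}$ possible patterns on equally many active boxes.

Let $O=\varprojlim\Z^k/p_j\Z^k$, with Haar measure, and regard the $s_j$ as functions on $O$.
On $X=O\times\Z/2\Z$ define
\[
T^v(o,s)\ =\ \Big(o+v,\ s+\sum_j\big(s_j(o+v)-s_j(o)\big)\Big).
\]
The $j$th term is nonzero with probability at most $k|v|/m_j$, so the sum is a.s.\ finite.
Let $\mu$ be an ergodic invariant measure that projects to Haar measure.
The resulting system is free.
We write $s(x)$ for the second coordinate of $x$.

\textbf{Step 2: slow entropy.}
Slow entropy can be computed on a generating sequence of partitions \cite[Proposition 1]{KT97}, \cite{Lot22}.
So it is enough to consider the partition $P$ given by $s$ and $o\bmod p_i$, for fixed $i$.
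Let $m_j\le r<m_{j+1}$ with $j>i$, and put $s'=s(x)-\sum_{l\le j+1}s_l(o)$.
For each $v\in F_r$, we have
\[
s(T^vx)\ =\ s'+\sum_{l<j}s_l(o+v)
\]
outside a set of measure at most $\frac1j+\frac1{j+1}+\sum_{l>j+1}kr/m_l\le\frac3j$.
The right side is determined by $s'$ and $o\bmod p_{j-1}$.
By Markov's inequality, for fixed $\eps$ and large $j$ we get
\[
\cov(\mu,P,F_r,\eps)\ \le\ 2p_{j-1}^k\ \le\ \tfrac2j\,U(|F_r|).
\]
Hence $\hs^U(\X)=0$.

\textbf{Step 3: no Lipschitz extension.}
Suppose that $\X$ is a factor of a Lipschitz system.
By Theorem \ref{thm:sharp}(1), that system has a two-set partition $Q\in\PP_1$ such that the event $\mathcal E=\{Q\ne s\}$ has probability less than $\frac1{10}$.
Let $\mathcal A_j$ be the event that $o\bmod p_j$ lies in an active box.
These events are independent, with probabilities $1/j$.
Bessel's inequality gives
\[
\sum_j\frac1j\big(\mathbb P(\mathcal E\,|\,\mathcal A_j)-\mathbb P(\mathcal E)\big)^2\ <\ \infty,
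\]
so $\mathbb P(\mathcal E\,|\,\mathcal A_j)\le\frac15$ for infinitely many $j$.

Fix such a $j$, and condition on $\mathcal A_j$.
The values of $s_j$ on the blocks of the box that contains $o$ are then $b_j$ independent fair bits.
The functions $s_l$ with $l>j$ are constant on this box.
So for $o+v$ in the box,
\[
s_j(o+v)\ =\ s(T^vx)-s''-\sum_{l<j}s_l(o+v),\qquad s''=s(x)-\sum_{l\le j}s_l(o).
\]
Replacing $s(T^vx)$ by the value of $Q$ at $v$ gives a guess for $s_j(o+v)$.
The guess depends only on $Q^{F_{n_j}}$, $s''$ and $o\bmod n_j$.
By invariance, its error probability averaged over the box is $\mathbb P(\mathcal E\,|\,\mathcal A_j)\le\frac15$.

Read the guess at the same relative position in each block, and choose this position so that the average error is at most $\frac15$.
By Fano's inequality, the resulting $b_j$ guesses have entropy at least $cb_j$, where $c=\log2-H(\frac15,\frac45)>0$.
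Since $(s'',o\bmod n_j)$ takes at most $2n_j^k$ values, we conclude that
\[
H(Q^{F_{n_j}})\ \ge\ \frac1j\Big(cb_j-\log(2n_j^k)\Big).
\]
Now $b_j=n_j^{k(1-1/j)}$, $n_j\ge2^j$ and $k\ge2$, so the right side divided by $n_j$ tends to infinity.
This contradicts $Q\in\PP_1$.
\end{proof}

\begin{remark}
The odometer in this example has a $C^\infty$ model by Theorem \ref{thm:main}.
The extension is isometric, so by \cite{Lot22} its relative slow entropy vanishes for every rate function.
Thus no bound on relative slow entropy can guarantee that smooth realizability passes from a factor to an extension.
\end{remark}

\end{document}
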